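\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\bH{\mathbb H}\def\bK{\mathbb K}\def\d{{\rm d}}\def\cs{c_{\rm s}}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cY{\mathcal Y}\def\cW{\mathcal W}
\def\sw{\mathsf w}\def\sd{\mathsf d}\def\se{\mathsf e}\def\sE{\mathsf E}
\def\fq{\mathfrak q}\def\bj{\mathbf j}\def\eps{\varepsilon}\def\p{\partial}
\def\la{\langle}\def\ra{\rangle}\def\wt{\widetilde}

\title{Landau's phonon law for interacting Bose gases}
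\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bosons in dimension $d\ge2$ with a smooth repulsive pair interaction of positive type, at a fixed small coupling constant and a fixed large density. We prove that in the thermodynamic limit the free energy is, as the temperature tends to zero, that of a gas of free phonons moving at the exact speed of sound. In three dimensions this is Landau's $T^4$ law. We also prove that in a box of side $L\to\infty$ the whole energy-momentum spectrum on the scale $1/L$ converges to that of free phonons. The proof combines a functional integral whose action has a coercive real part with a renormalization group which keeps track of vortices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Landau's theory of superfluidity \cite{Lan} starts from the postulate that the only low-energy excitations of an interacting Bose fluid are phonons. Its first quantitative consequence is that the thermal part of the free energy is proportional to $T^4$, with a constant determined by the speed of sound. Bogoliubov \cite{Bog} explained the postulate for weak interactions, by an approximation whose error he did not control. In this article we prove both the postulate and the $T^4$ law, for a continuum gas whose density and interaction stay fixed as the volume tends to infinity.

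We consider the Hamiltonian
\[
H_N=\sum_{i=1}^N-\Delta_{x_i}+\lambda\sum_{1\le i<j\le N}w(x_i-x_j)
\]
on the symmetric functions in $L^2((\R^d/L\Z^d)^N)$, where $w$ is periodized. We denote by $e(\rho)$ and $f(T,\rho)$ the ground state energy and the free energy per unit volume, in the limit $L\to\infty$ with $N/L^d\to\rho$. These limits exist and are convex in $\rho$ \cite{Rob,Rue}. In our units the speed of sound is
\[
\cs=\sqrt{2\rho\,e''(\rho)}.
\]
We assume that $\lambda$ is small and that $\lambda\rho$ is of order one, and we do not let $\lambda$ tend to zero. For $d=3$ our main result reads
\[
\boxed{f(T,\rho)=e(\rho)-\frac{\pi^2}{90}\,\frac{T^4}{\cs^3}+o(T^4)\qquad\text{as }T\to0.}
\]
Its counterpart in a finite box is that, at low energy,
\[
\boxed{H_N\simeq\inf\sigma(H_N)+L^{-1}\,\bH+o(L^{-1}),}
\]
where $\bH$ is the Hamiltonian of free phonons with dispersion relation $\cs|p|$.

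Bogoliubov's spectrum was derived in the mean-field regime by Seiringer \cite{Sei}, by Grech and Seiringer \cite{GS}, and in great generality by Lewin, Nam, Serfaty and Solovej \cite{LNSS}, who also obtained the free energy. Derezi\'nski and Napi\'orkowski \cite{DN} let the volume grow slowly with the density. The Gross--Pitaevskii regime, and somewhat larger boxes, were treated in \cite{BBCS,BCS}. In all these works the coupling or the density changes with the size of the box. The problem at fixed density is discussed in \cite{CDZ}.

In the thermodynamic limit, the energy of the dilute gas is known to second order \cite{FS}, and the corresponding thermal correction appears in \cite{HHNST}. The error in such expansions does not vanish with $T$, so they do not decide the behavior as $T\to0$. Condensation and Bogoliubov's depletion formula have recently been obtained for the dilute gas \cite{OA}. We do not use these results.

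Our method is not that of \cite{LNSS}. We compute the partition function on a large space-time torus and read the spectrum from it. A renormalization group approach to the Bose gas was developed order by order in \cite{Ben,CG}, and for the small field part of a lattice functional integral in \cite{BFKT}. The obstacles are that the action is complex, that the phase of the field is massless, and that it has vortices. We deal with the first by a field-dependent deformation of the contour, after which the real part of the action is coercive for all fields. The other two are treated together, by an iteration which needs only pointwise Gaussian bounds.

Several ingredients are borrowed. Coherent states are combined with an auxiliary Gaussian field in \cite{FKSS,Sal}. The iteration follows the scheme of Brydges and Yau \cite{BY,Bry}, with finite range covariances built from polynomials as in \cite{Bau}, and with quadratic weights transported by the flow as in \cite{ABKM}. Vortex loops in classical models at low temperature were controlled in \cite{FrS}; see also \cite{Bal}.

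The results are stated in Section~\ref{sec:results}. Section~\ref{sec:integral} contains the functional integral and Section~\ref{sec:RG} the renormalization group. They are joined in Section~\ref{sec:massive}, and the theorems are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:results}

\subsection{Assumptions}

We fix $d\ge2$ and make two assumptions.

\medskip
\noindent(A1) (Interaction). {\it We have $w=v*v$, where $v\in C_c^\infty(\R^d)$ is even, $v\ge0$ and $\int v=1$.}

\medskip
\noindent(A2) (Weak coupling). {\it The product $\lambda\rho$ belongs to a compact interval $I\subset(0,\infty)$, and $0<\lambda\le\lambda_0$, where $\lambda_0>0$ is a small constant depending only on $d$, $v$ and $I$.}

\medskip
The first assumption implies $w\ge0$ and $\widehat w\ge0$, as in \cite{Sei}. The second says that there are many particles within the range of $w$, while the mean field is of order one. No condensation is assumed. Dilute gases and hard cores are not covered.

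\subsection{The phonon Hamiltonian}

We first need to know that the speed of sound is well defined.

\begin{theorem}[Speed of sound]\label{thm:sound}
Under {\rm(A1)--(A2)}, the function $e$ is twice continuously differentiable near $\rho$, and $e''(\rho)>0$. Moreover, $\cs^2/(2\lambda\rho)\to1$ as $\lambda\to0$, uniformly for $\lambda\rho\in I$.
\end{theorem}

Thus $\cs$ is close to Bogoliubov's value $\sqrt{2\lambda\rho}$. On the bosonic Fock space over $\ell^2(2\pi\Z^d\setminus\{0\})$ we define
\[
\bH=\sum_{p\ne0}\cs|p|\,a_p^*a_p,\qquad \mathbb P=\sum_{p\ne0}p\,a_p^*a_p.
\]

\subsection{Convergence of the excitation spectrum}

Let $P=-i\sum_j\nabla_{x_j}$ be the total momentum and $E(N)=\inf\sigma(H_N)$. We write $\lambda_1(A)\le\lambda_2(A)\le\cdots$ for the eigenvalues of an operator $A$, with multiplicity.

\begin{theorem}[Excitation spectrum]\label{thm:spectrum}
Assume {\rm(A1)--(A2)} and let $L\to\infty$ with $N/L^d\to\rho$.

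\smallskip
\noindent$(i)$ \emph{(Eigenvalues).} For every $j\ge1$,
\[
\boxed{\lim L\big(\lambda_j(H_N)-E(N)\big)=\lambda_j(\bH).}
\]

\noindent$(ii)$ \emph{(Momenta).} For every $p\in2\pi\Z^d$, the same holds with $H_N$ restricted to $\{P=p/L\}$ and $\bH$ restricted to $\{\mathbb P=p\}$.

\smallskip
\noindent$(iii)$ \emph{(Partition function).} For every $\tau>0$,
\[
\lim\Tr e^{-\tau L(H_N-E(N))}=\Tr e^{-\tau\bH}.
\]
\end{theorem}

In particular the spectral gap is $(2\pi\cs+o(1))/L$. Since the multiplicities converge, there is no state of energy $O(1/L)$ other than the phonon states. As $\bH\ge\cs|\mathbb P|$, Landau's inequality between energy and momentum holds asymptotically on this scale.

\subsection{Positive temperature}

In the next result the volume tends to infinity first. We set
\[
\gamma_d=-\int_{\R^d}\log\big(1-e^{-|p|}\big)\frac{\d p}{(2\pi)^d},
\qquad\text{so that}\quad \gamma_2=\frac{\zeta(3)}{2\pi},\quad\gamma_3=\frac{\pi^2}{90}.
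\]

\begin{theorem}[Landau's law]\label{thm:Landau}
Under {\rm(A1)--(A2)},
\[
\boxed{\lim_{T\to0}\frac{e(\rho)-f(T,\rho)}{T^{d+1}}=\frac{\gamma_d}{\cs^{\,d}}.}
\]
The entropy density, defined by either one-sided derivative of $-f$ in $T$, is asymptotic to $(d+1)\gamma_d\,(T/\cs)^d$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:Landau} does not follow from Theorem~\ref{thm:spectrum}, which concerns $T$ of order $1/L$. It requires boxes much larger than $1/T$, in which the problem becomes $d$-dimensional at large distances. For $d=2$ one then meets the charged vortices of the Kosterlitz--Thouless theory.
\end{remark}

\noindent{\bf Notation.} We set $D=d+1$. The constants $C,c>0$ depend only on $d$, $v$ and $I$, unless stated otherwise, and $X\lesssim Y$ means $X\le CY$. We write $M[F]=\la F,MF\ra$ for a quadratic form, and $\p$ for the exterior derivative on the lattice $\Z^D$. Thus $1$-forms live on bonds and $2$-forms on plaquettes.

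\section{The functional integral}\label{sec:integral}

The main result of this section is Proposition~\ref{prop:stability}, which says that the action is locally coercive.

\subsection{Coherent states and an auxiliary field}

Let $\varrho$ vary in a compact interval of $(0,\infty)$ containing a neighborhood of $I$, and let $\mu=\varrho-\lambda w(0)/2$. On Fock space, with number operator $\cN$, we consider
\[
\bK=\bigoplus_N(H_N-\mu N)+\frac{\varrho^2L^d}{2\lambda}
=\d\Gamma(-\Delta)+\frac\lambda2\int\Big(\sum_jv(x-x_j)-\frac\varrho\lambda\Big)^2\d x .
\]
We write $\bK(k)$ and $H_N(k)$ when $-\Delta$ is replaced by $(-i\nabla+k)^2$.

Let $a\in[1,2]$ be such that $L_0=L/a$ is an integer. To $z=(t,x)\in\Z^D$ we associate the cell $[t,t+1)\times C_x$, where $C_x=ax+[0,a)^d$. Let $\beta\ge2$ be an integer and $y\in\Z^d$. The torus $\T$ is the quotient of $\Z^D$ by the periods $(0,L_0e_i)$ and $(\beta,y)$. For $h=(\varphi/\beta,ak)$, with $y=0$ or $k=0$, we study
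\[
Z(h)=\Tr\big[e^{-i\varphi\cN}e^{iay\cdot P}e^{-\beta\bK(k)}\big].
\]

We introduce complex functions $\psi_t(x)$ and real functions $\eta_t(s,x)$, with $t\in\Z$ and $0\le s\le1$. Under a period $\gamma$, the field $\eta$ is invariant and $\psi$ is multiplied by $e^{ih\cdot\gamma}$. On each cell we expand both fields in the product cosine basis, and we keep the indices whose components are at most $n$. Let $u_t$ solve
\begin{equation}\label{eq:heat}
\p_su=\Delta u+i(v*\eta_t)u,\qquad u(0)=\psi_t .
\end{equation}
Then
\begin{equation}\label{eq:integral}
Z(h)=\lim_{n\to\infty}\int\exp\Big(-\frac1\lambda\sum_{z\in\T}s_z\Big)\,\d\eta\,\d\psi,
\end{equation}
where
\[
s_z=\int_{C_x}\big(|\psi_t|^2-\overline{\psi_{t+1}}\,u_t(1)\big)+\int_0^1\!\!\int_{C_x}\Big(\frac{\eta_t^2}2+i\varrho\,\eta_t\Big).
\]
The measure is normalized so that $\exp(-(\|\psi\|^2+\|\eta\|^2/2)/\lambda)$ has mass one.

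Indeed, by the Feynman--Kac formula, the integral over $\eta_t$ gives the matrix element between coherent states of an operator $\mathbb U_n$. This operator is $e^{-\bK}$, except that in its path integral the function $\sum_jv(\cdot-x_j(s))-\varrho/\lambda$ is projected on the retained modes. Since the constant mode is retained, dominated convergence gives $\mathbb U_n\to e^{-\bK}$ in Hilbert--Schmidt norm. The integral over $\psi_t$ inserts the projection on the Fock space of the retained modes, which tends strongly to one. This proves \eqref{eq:integral}. All estimates below are uniform in $n$, $\varrho$ and $a$.

\subsection{Deformation of the contour}

If a function $g$ on a cell has cosine coefficients $g_k$, we define its \emph{weak norm} by
\[
|g|_-^2=\sum_kJ_k|g_k|^2,\qquad J_k=\prod_i(1+k_i)^{-2}.
\]
The trace of $J$ is bounded uniformly in $n$. Let $r_ze^{i\theta_z}$ be the average of $\psi_t$ over $C_x$, and let $\eta_z$ be the restriction of $\eta_t$ to the cell. Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We set
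\[
b_z=\gamma\big({\rm cl}(r_z-\sqrt\varrho)+K_0\zeta_z\big),\qquad \zeta_z=\zeta(|\eta_z|_-/\eta_0),
\]
where ${\rm cl}(s)=\max(-1,\min(s,1))$. The constants $\eta_0$, $K_0$ and $\gamma$ will be fixed in this order, with $\gamma(1+K_0)\le1$.

The integrand in \eqref{eq:integral} is entire in the constant mode of $\eta_z$, with Gaussian decay in horizontal strips. We may therefore replace $\eta_z$ by $\eta_z+ib_z$, one cell at a time. This produces a bounded Jacobian for each cell, equal to one when $|\eta_z|_-\le\eta_0$. From now on $s_z$ and $u_t$ denote the quantities after this replacement.

We use the coordinates $\phi=(m,F)$. Here $F$ is the $1$-form $\p\theta$ reduced to $(-\pi,\pi]$, and
\[
m_z=\big(\sqrt2\,(e^{-i\theta_z}\psi_t-\sqrt\varrho)|_{C_x},\ \eta_z\big)=(m_z^0,m_z^\perp,\eta_z).
\]
The component $m_z^0$ is the real constant mode, and $m^\perp_z$ collects the nonconstant modes of $\psi_t$. We regard $m_z$ as a vector of a real Euclidean space, with the $L^2$ norm $|m_z|$. A field is \emph{admissible} if $r_z\ge0$, $|F|\le\pi$ and $\p F\in2\pi\Z$. If $F_z\in\R^D$ denotes the values of $F$ on the bonds starting at $z$, we write
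\[
\|\phi\|_Y^2=\sum_{z\in Y}\big(|m_z|_-^2+|F_z|^2\big),\qquad
\|\phi\|_{+,Y}^2=\|\phi\|_Y^2+\sum_{z\in Y}|m_z^\perp|^2 .
\]
The map $(\psi,\eta)\mapsto(\overline\psi,-\eta)$ sends $F$ to $-F$ and $s_z$ to $\overline{s_z}$. We call it \emph{conjugation}. All our constructions commute with it.

\subsection{Local expansion}

\begin{lemma}[Local expansion]\label{lem:local}
Let $g$ be $s_z-|m_z|^2/2$ or one of the real quantities
\begin{equation}\label{eq:list}
\int\chi|\psi_t|^2,\quad\Re\int\chi\,\overline{\psi_{t+1}}u_t(1),\quad\int_0^1\!\!\int\chi|u_t|^2,\quad b_z\int_0^1\!\!\int\chi|u_t|^2,
\end{equation}
where $\chi$ is bounded and supported at a bounded distance from $C_x$. On admissible fields we have $g=\sum_Yg_Y$, where $Y$ runs over the finite connected sets containing $z$. The function $g_Y$ depends only on the fields in $Y$, is defined for all real $\phi$, and is analytic near zero. Let $g_Y^{(i)}$ be its Taylor terms and $\tau_Y=Ce^{-c|Y|^2}$.

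\smallskip
\noindent$(i)$ We have $|g_Y-g_Y^{(0)}-g_Y^{(1)}|\le\tau_Y\|\phi\|_{+,Y}^2$.

\smallskip
\noindent$(ii)$ For $g=s_z-|m_z|^2/2$ we have $|g_Y^{(2)}|\le\tau_Y\|\phi\|_Y^2$. The remainder $\cR_{z,Y}=g_Y-\sum_{i\le2}g_Y^{(i)}$ is a polynomial of degree at most two in $m^\perp$, whose Hessian has trace norm at most $\tau_Y$. It satisfies
\[
|\cR_{z,Y}|\le\tau_Y\big(\|\phi\|_Y^2+N_Y[m^\perp]\big),
\]
where $N_Y\ge0$ has trace at most one and depends only on the other variables. If $\|\phi\|_Y\le c/|Y|$, then $|\cR_{z,Y}|\le\tau_Y\|\phi\|_Y^3$.
\end{lemma}

\begin{proof}
The statements are clear for the terms not containing $u_t$. Each other term is a sum, over two cells $z'$ and $z''$, of forms which are sesquilinear in the restrictions of $\psi$ to these cells. We apply inclusion-exclusion to the set $Y'$ of cells where $\eta+ib$ is not replaced by zero. To $(z',z'',Y')$ we associate, in a translation covariant way, a smallest connected set $Y$ containing it and $z$. We write $\theta_{z'}-\theta_{z''}$ as the sum of $F$ along a path in $Y$. At most $C^{|Y|}$ triples give the same $Y$.

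In the Feynman--Kac formula the term $(z',z'',Y')$ carries the factor $\prod_{y\in Y'}(e^{X_y}-1)$. Here $X_y$ is the contribution of the cell $y$ to the integral of the potential along the path, or the two paths. This factor is bounded by $C^{|Y|}$, and it vanishes unless the paths visit $c|Y|$ cells. A Brownian path does so in unit time with probability at most $\tau_Y$. Hence the form has norm at most $\tau_Y$, for every real $\eta$.

For $s_z$ the same bound holds for the kernel pointwise, and for the trace norm. To see the latter, cut the path at time $1/2$. This writes the operator as a sum of $3^{|Y'|}$ products of two Hilbert--Schmidt operators, one of which has norm at most $\tau_Y$.

Next let $\eta$ be complex and supported in $Y$, with $\sum_z|\eta_z|_-\le1$, and put $W(s)=\int_0^sv*\eta$. Integrating the cosine series in time gives, for every $l$,
\begin{equation}\label{eq:W}
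\|W\|_{L^2_sC^l_x}+\|W(1)\|_{C^l}\le C_l\sum_z|\eta_z|_- .
\end{equation}
If $u$ solves \eqref{eq:heat}, then $\wt u=e^{-iW}u$ solves $\p_s\wt u=(\nabla+i\nabla W)^2\wt u$. For every integer $l$ the energy estimate reads
\[
\p_s\|\wt u\|_{H^l}^2+\|\wt u\|_{H^{l+1}}^2\le C_l\big(1+\|W(s)\|^2_{C^{|l|+3}}\big)\|\wt u\|^2_{H^l}.
\]
So $\wt u(s)$ is bounded in $L^2$ and analytic in $\eta$, and the propagator up to time one is bounded from $H^{-l}$ to $H^l$. Its kernel has bounded derivatives of all orders, so the associated form on two cells is bounded in the weak norms.

The factor $e^{iW(s)}$ cancels in $|u|^2$, and $b$ is linear in $m^0$ near zero. Therefore $g_Y$ is analytic and bounded by $C^{|Y|}$ on the complex ball of radius $c/|Y|$, for the norm $\|\cdot\|_{+,Y}$ in general and for $\|\cdot\|_Y$ in case $(ii)$. On the real points of this ball it is bounded by $\tau_Y$. In case $(ii)$ we use here interpolation between the pointwise bound on the kernel and the bounds on its derivatives.

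The two-constants theorem, applied to $s\mapsto g_Y(s\phi)$, now gives the Taylor estimates in the ball, with a smaller $c$. Outside the ball we use the bounds on the norm and on the trace norm, and absorb powers of $|Y|$ into $\tau_Y$.
\end{proof}

Differentiating at $\phi=0$ shows that the constant and linear Taylor terms of $\sum_zs_z$ add up to $i\varrho a^d\sum_zF_{z,0}$. We now add to $s_z$ the term $C_1\sum(1-\cos\p F)$, summed over the plaquettes at $z$. It vanishes on admissible fields and satisfies Lemma~\ref{lem:local}. We denote by $Q_z$ the quadratic Taylor term of $s_z$, and $Q=\sum_zQ_z$.

\subsection{Stability}

Let $R$ be a large integer and tile $\Z^D$ by cubes $B$ of side $R$. Let $\chi_B$ be the partition of unity by products of tent functions centered at these cubes, so that $|\nabla\chi_B|\le1/R$. Let $B^*$ be the concentric cube of side $5R$, and put
\[
\cR_B=\sum_z\chi_B(z)\sum_{|Y|\le R}\cR_{z,Y}.
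\]

\begin{proposition}[Stability]\label{prop:stability}
The constants $\eta_0$, $K_0$, $\gamma$ and $C_1$ can be chosen so that the following holds for large $R$. There are real quadratic forms $\cP_B$, with $|\cP_B(\phi)|\le C\|\phi\|^2_{+,B^*}$, such that $-\Re\cR_B\le\cP_B$ on the fields which are admissible in $B^*$. Moreover, for every set $\mathcal X$ of cubes, possibly empty, and every real $\phi$,
\begin{equation}\label{eq:stability}
\Re Q(\phi)-\sum_{B\in\mathcal X}\cP_B(\phi)\ge c\big(|m|^2+|F|^2\big).
\end{equation}
\end{proposition}

\begin{proof}
The functions $v_x=v*1_{C_x}\ge0$ form a partition of unity. With $u=u_t$, we define
\begin{gather*}
A_z^2=a^{-d}\int_0^1\!\!\int v_x|u|^2,\qquad
\sd_z=\int_0^1\!\!\int v_x|\nabla u|^2+\frac12\int v_x|\psi_{t+1}-u(1)|^2,\\
\se_z=\sd_z+a^d\big(b_z(A_z^2-\varrho)-b_z^2/2\big),\qquad \sE_z=\sd_z+|\eta_z|_-^2+b_z^2 .
\end{gather*}
A tilde on $\sd_z$ or $\sE_z$ denotes the sum over the cells with the same $t$ within a fixed distance of $z$. We write $\Omega$ for a fixed large cube around $C_x$.

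\subsubsection*{Step 1. The field is almost constant near a cell}
Poincar\'e's inequality and the local $L^2$ identity for $u$ give
\begin{equation}\label{eq:amplitude}
\sup_s\|u(s)\|_{L^2(\Omega)}\lesssim A_z+\wt\sd_z^{1/2},\qquad |A_z-A_{z'}|\lesssim\wt\sd_z^{1/2},
\end{equation}
for nearby cells $z'$ with the same $t$. Let $\omega$ be the maximum of $|\eta_{z'}|_-+|b_{z'}|$ over such cells. Suppose that $\omega\le1$, and put $\epsilon=\wt\sd_z^{1/2}+\omega A_z$.

The function $\wt u=e^{-iW}u$, with $W=\int_0^sv*\eta$ real, solves $\p_s\wt u=e^{-iW}\Delta u-(v*b)\wt u$. By \eqref{eq:W} and \eqref{eq:amplitude}, its gradient is $O(\epsilon)$ in $L^2_sL^2(\Omega)$, and $\p_s\wt u$ is $O(\epsilon)$ in $L^1_sH^{-1}(\Omega)$. Hence $\wt u$ is within $C\epsilon$ of a constant $u_*$ in $L^2_sL^2(\Omega)$. Testing the equation with $\wt u-u_*$ times a cutoff gives the same bound uniformly in $s$, on a smaller cube.

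By \eqref{eq:W} again, $u$ is within $C\epsilon$ of $u_*$ at $s=0$, at $s=1$, and in $L^2_s$. The same is then true of $\psi_{t+1}$. It follows that
\begin{equation}\label{eq:close}
|r_z-A_z|\lesssim\epsilon,\qquad |m^0_z|+|m_z^\perp|+|F_z|\lesssim\epsilon+|A_z-\sqrt\varrho|.
\end{equation}

\subsubsection*{Step 2. A weighted inequality}
We claim that, for all admissible fields,
\begin{gather}
|m_z^0|^2+|m_z^\perp|^2+|F_z|^2+(b_z/\gamma)^2\lesssim(A_z-\sqrt\varrho)^2+\wt\sE_z,\label{eq:one}\\
{\rm cl}(r_z-\sqrt\varrho)(A_z^2-\varrho)\ge c(A_z-\sqrt\varrho)^2-C\wt\sE_z-2A_z^2\sum_{z'\text{ near }z}\zeta_{z'},\label{eq:two}
\end{gather}
with constants independent of $\gamma$.

If $A_z$ is bounded by a large constant and $\wt\sE_z$ is small, both follow from \eqref{eq:close} and from ${\rm cl}(A-\sqrt\varrho)(A^2-\varrho)\ge c(A-\sqrt\varrho)^2$. In the remaining cases the right side of \eqref{eq:one} is at least $c(1+A_z^2)$, so \eqref{eq:one} follows from \eqref{eq:amplitude}. The bound \eqref{eq:two} is obvious if $\wt\sE_z\ge c(1+A_z^2)$, and also if $A_z$ is large and some nearby $\zeta_{z'}$ equals one. Otherwise $A_z$ is large and $\epsilon$ is a small fraction of $A_z$, provided $\eta_0$ and $\gamma(1+K_0)$ are small. Then $r_z\ge A_z/2$ and ${\rm cl}(r_z-\sqrt\varrho)=1$, which gives \eqref{eq:two}.

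Let $\chi>0$ be a summable weight whose values at adjacent cells have ratio at most three. We multiply \eqref{eq:two} by $\chi(z)$ and sum. By \eqref{eq:amplitude}, for $K_0$ large the last term is compensated by $K_0\zeta_z(A_z^2-\varrho)\ge K_0\zeta_zA_z^2-C\sE_z$. Therefore
\[
\sum_z\chi\,\se_z\ge\sum_z\chi\big(\sd_z+c\gamma(A_z-\sqrt\varrho)^2-C\gamma\sE_z-Cb_z^2\big).
\]
By \eqref{eq:one}, the terms $b_z^2$ carry a factor $\gamma^2$ and can be absorbed. We fix $\gamma$ small and use \eqref{eq:one} once more, to obtain
\begin{equation}\label{eq:weighted}
\sum_z\chi\,\se_z\ge\sum_z\chi\Big(c\big(|m_z^0|^2+|m_z^\perp|^2+|F_z|^2\big)-\frac14|\eta_z|_-^2\Big).
\end{equation}

\subsubsection*{Step 3. Comparison of $\se_z$ with $s_z$}
The local $L^2$ identity for $u$ shows that
\begin{multline*}
\se_z=\int v_x\Big(\frac{|\psi_t|^2+|\psi_{t+1}|^2}2-\Re\overline{\psi_{t+1}}u(1)\Big)+\frac12\int_0^1\!\!\int(\Delta v_x)|u|^2\\
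+\sum_{x'}(b_{t,x}-b_{t,x'})\int_0^1\!\!\int v_xv_{x'}|u|^2-a^d\Big(\varrho b_z+\frac{b_z^2}2\Big).
\end{multline*}
We have $1_{C_x}-v_x=\sum_{x'}(1_{C_x}v_{x'}-1_{C_{x'}}v_x)$ and $\Delta v_x=\sum_{x'}(v_{x'}\Delta v_x-v_x\Delta v_{x'})$. Hence
\begin{equation}\label{eq:flux}
\Re s_z-|\eta_z|^2/2-\se_z=\sum_{z'}\mathsf f_{zz'},
\end{equation}
where $\mathsf f_{zz'}=-\mathsf f_{z'z}$ has finite range and is a combination of the quantities \eqref{eq:list}. In particular $\se_z$ has an expansion as in Lemma~\ref{lem:local}$(i)$. Its constant term and its linear term in $m$ vanish, by the definition of $\se_z$. Its linear term in $F$ vanishes by conjugation.

We first take $\chi=1$ on a torus and expand \eqref{eq:weighted} and \eqref{eq:flux} to second order. This gives $\Re Q\ge c(|m|^2+|F|^2)$ whenever $\p F=0$, constant forms included. The Fourier symbol of $\Re Q$ is Lipschitz continuous, and at zero momentum every form is closed. So the symbol is coercive near zero momentum, and it is coercive elsewhere if $C_1$ is large. Thus $\Re Q\ge c(|m|^2+|F|^2)$ for all real $\phi$.

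\subsubsection*{Step 4. Conclusion}
Let $\phi$ be admissible in $B^*$. We extend $m$ by zero and $\theta$ by projection on the nearest point of $B^*$. We apply \eqref{eq:weighted} with $\chi=\chi_B+R^{-1}e^{-{\rm dist}(\cdot,B^*)}$. In \eqref{eq:flux} we subtract the constant and linear terms, multiply by $\chi_B$ and sum by parts.

By Lemma~\ref{lem:local}$(i)$, three errors are bounded by $CR^{-1}\|\phi\|^2_{+,B^*}$: the fluxes, the second term of $\chi$, and the sets with $|Y|>R$. Let $Q_z^R$ be $Q_z$ without these sets. We obtain $-\Re\cR_B\le\cP_B$, with
\[
\cP_B=\sum_z\chi_B\Big(\Re Q_z^R-c\big(|m_z^0|^2+|m_z^\perp|^2+|F_z|^2\big)-\frac{|\eta_z|^2}2+\frac{|\eta_z|_-^2}4\Big)+\frac CR\|\phi\|^2_{+,B^*}.
\]
The terms $|\eta_z|^2/2$ cancel, so $|\cP_B|\le C\|\phi\|^2_{+,B^*}$.

Finally let $\chi'=1-\sum_{B\in\mathcal X}\chi_B$. Then $\sum_z\chi'Q_z(\phi)$ differs from $Q(\sqrt{\chi'}\phi)$ by at most $CR^{-1/2}(|m|^2+|F|^2)$. Together with Step 3, this gives \eqref{eq:stability}.
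\end{proof}

\section{Renormalization of a gas of defects}\label{sec:RG}

This section is independent of the previous one. Here, and only here, $X\lesssim Y$ means $X\le R^CY$. The constants $C$ and $c$ remain independent of $R$.

\subsection{Defects}

A \emph{metric} is a real, symmetric, translation invariant operator $G$ on $1$-forms, of range at most $R$, with $c\le G\le C$ and kernel bounded by $Ce^{-c|z-z'|}$. We put $\cD=\p^*G\p$. This is a scalar operator, which also acts on forms componentwise. We fix $\fq\ge1$ and a vector $\bj\in\R^D$.

A \emph{block} of side $\ell\ge R$ is the image in $\T$ of a cube $\ell z+[0,\ell)^D$. A \emph{defect} $\alpha$ consists of the following data:
\begin{itemize}
\item a connected union $X$ of $|X|$ blocks, where blocks sharing a corner are adjacent;
\item a closed $\fq\Z$-valued $2$-form $q^0$ and a real $1$-form $\xi$, both supported in $X$, with \emph{vorticity} $q=q^0+\p\xi$;
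\item a function $K$ of the restriction of a $1$-form $F$ to $X$, a weight $\sw\ge0$, and a quadratic form $0\le M\le\kappa G$ supported in $X$, such that $|K(F)|\le\sw\,e^{M[F]/2}$.
\end{itemize}
The number $\kappa$ will stay below a fixed constant smaller than one. A \emph{gas} is a countable collection of defects, and its norm is
\[
\sup_B\sum_{\alpha:\,X_\alpha\supset B}\sw_\alpha\,e^{\Lambda(|X_\alpha|+\Tr M_\alpha)},
\]
where $\Lambda$ is a large constant independent of $R$. The norm with $2\Lambda$ in place of $\Lambda$ is called the \emph{strong norm}. The partition function of the gas is
\begin{equation}\label{eq:I}
\mathcal I(h)=\sum_{\mathfrak A}\int_{\mathfrak F_{\mathfrak A}(h)}e^{-G[F]/2+i\bj\cdot\sum_zF_z}\prod_{\alpha\in\mathfrak A}K_\alpha(F)\,\d F .
\end{equation}
The sum runs over the finite families of defects whose sets $X_\alpha$ do not touch. The domain is
\[
\mathfrak F_{\mathfrak A}(h)=\Big\{h+\p\theta+\fq\mathsf n+\sum_{\alpha\in\mathfrak A}\xi_\alpha\ :\ \theta\text{ real},\ \mathsf n\text{ integer-valued},\ \fq\,\p\mathsf n=\sum_{\alpha\in\mathfrak A}q^0_\alpha\Big\}.
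\]
It is a countable union, possibly empty, of translates of the space of exact forms. Lebesgue measure is normalized so that $e^{-G/2}$ has mass one on this space. The bound on $K$ is only needed at fields which can occur in \eqref{eq:I}. Defects with the same $X$, $q^0$ and $\xi$ exclude each other, so they can be split or merged linearly.

Our gases are invariant under block translations and under conjugation, which sends $K(F)$ to $\overline{K(-F)}$ and changes the signs of $q^0$ and $\xi$. The defects contained in a cube much smaller than the periods do not depend on the torus. All operations below preserve these properties.

We use two elementary facts. First, the sets of a family are at distance at least $\ell$ from each other, so the IMS formula gives
\begin{equation}\label{eq:IMS}
\sum_{\alpha\in\mathfrak A}M_\alpha\le(\kappa+C/\ell)G .
\end{equation}
Second, suppose that objects with supports $X_i$ and weights $u_i$ satisfy
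\[
\sup_B\sum_{X_i\supset B}u_ie^{|X_i|}\le\epsilon,
\]
with $\epsilon$ small. A \emph{cluster} is a finite set of objects whose supports have a connected union, and its weight is $\prod u_i$. Then the clusters of at least two objects which contain a given block have total weight at most $C\epsilon^2$. This \emph{tree bound} follows by summing over spanning trees, leaves first; see \cite{Bry}.

\begin{lemma}[Multiplication]\label{lem:mult}
Consider a gas of strong norm at most $\epsilon$, with $\epsilon$ small. Let $V_B$ depend on $F$ in the cube $\widehat B$ of $3^D$ blocks around $B$. Assume that $|V_B|\le\epsilon(1+N_B[F])$, where $N_B\ge0$ is supported in $\widehat B$ and $\Tr N_B\le1$.

Multiplying the integrand of \eqref{eq:I} by $\exp\sum_BV_B$ gives the partition function of a new gas. It consists of the old defects, the defects $K=V_B$ on $\widehat B$, and further defects of norm at most $C\epsilon^{3/2}$. The number $\kappa$ increases by at most $C(\epsilon^{1/4}+1/\ell)$.
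\end{lemma}

\begin{proof}
We have
\[
|e^{V_B}-1|\le C\epsilon^{3/4}e^{\epsilon^{1/4}N_B[F]},\qquad |e^{V_B}-1-V_B|\le C\epsilon^{3/2}e^{\epsilon^{1/4}N_B[F]}.
\]
Expand $\prod_B(1+(e^{V_B}-1))$, and group the resulting factors and the old defects into clusters. Each cluster is a new defect. The conclusion follows from \eqref{eq:IMS} and the tree bound.
\end{proof}

\subsection{One step}

We pass from blocks $B$ of side $\ell$ to blocks $B'$ of side $\ell'=\nu\ell$. We assume that $L_0$ is a multiple of $\ell'$, that $L_0\ge100\ell'$, and that one of the following holds:
\begin{itemize}
\item[(a)] $\beta$ and $y$ are multiples of $\ell'$, and either $\beta\ge100\ell'$, or $\beta=\ell'$ and $y=0$;
\item[(b)] $y=0$, $h=0$, $\beta\ge\nu$, and $\ell$ is a multiple of $\beta$.
\end{itemize}
In case (b) each block contains the whole time circle. A new block contains $\nu^{D'}$ old ones, with $D'=D$ in case (a) and $D'=d$ in case (b). We write $|B|$ for the number of sites of a block.

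Let $\delta$ be a real quadratic form on $\R^D$. A family of \emph{marginal defects with coefficient $\delta$} has one defect on each cube $\widehat B$. This defect has no vorticity, and its function is a quadratic form in $F$, equal to $|B|\,\delta[F]$ on constant forms. In the cases that occur, the family has norm $\lesssim|\delta|$.

\begin{proposition}[One step]\label{prop:step}
Let $\nu\ge R^C$, and consider a gas of norm $g\le\nu^{-8D}$. Then $\mathcal I(h)=e^{|\T|\Delta e}\,\mathcal I'(h)$, where $\mathcal I'$ is the partition function of a gas with blocks of side $\ell'$, the same metric, and vector $\bj+\Delta\bj$. Here $\Delta e$ and $\Delta\bj$ are real, and
\[
|\Delta e|\lesssim g/|B|,\qquad|\Delta\bj|\lesssim g/|B|^{1/2}.
\]
The new gas consists of marginal defects with a coefficient $|\delta'|\lesssim g$, and of other defects of norm $\lesssim g/\nu$. The number $\kappa$ increases by at most $C/\ell+g^{1/10}$.

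In case {\rm(a)}, suppose that the old gas consists of marginal defects with coefficient $\delta$ and of other defects of norm $g_1$. Then $\delta'-\delta$ depends only on the latter, and $|\delta'-\delta|\lesssim g_1$.
\end{proposition}

\begin{proof}
\subsubsection*{Step 1. Splitting the field}
Let $l=\lfloor\ell'/(CR)\rfloor$, and let $C_*\ge\|\cD\|$ be a constant. We define
\[
S=\Big(\frac{\sin l\vartheta}{l\sin\vartheta}\Big)^{2D+4},\qquad\sin^2\vartheta=\cD/C_*,\qquad S_\perp=(1-S^2)^{1/2}.
\]
Then $S$ is a polynomial in $\cD$, with $0\le S\le1$, and $1-S$ is divisible by $\cD$. Its symbol is at most $C(1+l|k|)^{-2D-4}$, and $S_\perp^2\ge c\min(1,l^2\cD)$. With $C$ large in the definition of $l$, all finite range operators below have range at most $\ell'/10$.

Write $\p^*GF=\sum_j\mathsf g_jF_j$, with scalar operators $\mathsf g_j$, and put $(\iota q)_i=\sum_j\mathsf g_jq_{ji}$. Then $\cD F=\p\p^*GF+\iota\,\p F$. Let $F^q=\cD^{-1}\iota q$, where the inverse is taken on functions of mean zero. If $q=\p F$, then $F$ is the $G$-orthogonal sum of its mean, an exact form, and $F^q$. For a closed $2$-form $q$ we define
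\[
\pi(q)=\frac{1-S^2}{\cD}\,\iota q=S_\perp^2F^q,\qquad \cE(q)=\frac12\Big\la q,\frac{1-S^2}\cD\,(G\wedge G)\,q\Big\ra .
\]
Both operators have finite range. Lagrange's identity in Fourier space gives $2\cE(q)\ge G[S_\perp F^q]$, with equality when $q$ is exact.

Let $\zeta$ be the random exact form with density $e^{-G/2}$. The covariance $\p\,S_\perp^2\cD^{-1}\p^*$ of $S_\perp\zeta$ has finite range. If $q=\p F_*$, then for any function $\Xi$,
\begin{equation}\label{eq:split}
\int_{F_*+\rm exact}e^{-G[F]/2}\,\Xi(F)=e^{-\cE(q)}\int_{SF_*+\rm exact}e^{-G[F]/2}\;\E\,\Xi\big(SF+\pi(q)+S_\perp\zeta\big).
\end{equation}
This is checked separately on the three orthogonal components of $F$. The substitution does not change $\sum_zF_z$. Modulo exact forms, we have $SF_*=F_*+(S-1)\cD^{-1}\iota q$. Hence \eqref{eq:split} preserves the form of the domains in \eqref{eq:I}, if we add $(S-1)\cD^{-1}\iota q_\alpha$ to $\xi_\alpha$.

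Let $0\le M\le\kappa G$ and $\kappa_1=(1+\kappa)/2$, and define
\[
M'[F]=\sup_E\big(M[SF+S_\perp E]-\kappa_1G[E]\big).
\]
We have $G[SF+S_\perp E]\le G[F]+G[E]$. It follows that $0\le M'\le\kappa G$, and also that $M'\le C\,SMS$. A Gaussian integral equals the maximum of its integrand times a determinant, which here is at most $e^{C\Tr M}$. Taking $E=S_\perp F^q+\zeta$, we find
\begin{equation}\label{eq:regulator}
e^{-\cE(q)}\,\E\,e^{M[SF+\pi(q)+S_\perp\zeta]/2}\le e^{C\Tr M-c\,\cE(q)}\,e^{M'[F]/2}.
\end{equation}
If $M$ is supported in $X$, then $\Tr M'\le C\Tr(S1_XS)\lesssim\nu^{-2}|X|$.

\subsubsection*{Step 2. Clusters and large defects}
In case (b) with $d=2$, we call a defect \emph{charged} if the flux of $q^0$ through a time slice is not zero. A defect is \emph{small} if $|X|\le\sqrt\nu$ and it is not charged. We split each small defect into $|X|$ equal parts, each marked by a block $B\subset X$. The \emph{shadow} of such a part is $\widehat{B'}$, where $B'\supset B$. The shadow of any other defect is the union of the cubes $\widehat{B'}$ with $B'$ meeting $X$. A shadow has at most $C(1+|X|/\nu)$ new blocks.

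We apply \eqref{eq:split} and group the defects of each family into clusters according to their shadows. By the finite range property the expectation factorizes, so each cluster becomes a new defect. We bound it by \eqref{eq:IMS} and \eqref{eq:regulator}, with $M=\sum M_\alpha$. If $\Lambda$ is large and $\nu\ge R^C$, the contribution of an old defect to the new weight in the strong norm, including the extra factor needed in the tree bound, is at most
\[
C\,\sw\,e^{\Lambda(|X|/2+\Tr M)}.
\]
Thus the clusters of at least two defects have strong norm $\lesssim\nu^{2D}g^2$. The single defects with $|X|>\sqrt\nu$ have strong norm $\lesssim\nu^De^{-\sqrt\nu/2}g$.

For a charged defect with $|X|\le\sqrt\nu$, let $\chi$ be a function of the two spatial variables which equals one on $X$ and varies on the scale $l$. The flux is the same through all time slices and is at least $\fq\ge1$ in modulus. Therefore
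\[
\beta^2\le|\la\chi,q_{12}\ra|^2\le C\,\cE(q)\,\la\chi,(\cD+l^{-2})\chi\ra\le C\beta\,\cE(q).
\]
By \eqref{eq:regulator}, these defects have strong norm $\lesssim\nu^De^{-c\beta}g$. All the contributions found so far are $\lesssim g/\nu$.

\subsubsection*{Step 3. Small defects lose their vorticity}
Let $\alpha$ be a small defect which forms a cluster by itself. Let $\Box$ be the set of sites within distance $4|X|\ell$ of the smallest box containing $X$. It is a box in case (a), and a box times the time circle in case (b). The compactly supported cohomology of these sets vanishes in degree two, except for the charge when $d=2$ in case (b). Hence $q^0=\fq\,\p\mathsf n$, with $\mathsf n$ integer-valued and supported near the smallest box.

Let $\omega$ be the form of least norm among the forms $\fq\mathsf n+\xi+\p\theta$, with $\theta$ supported within distance $3|X|\ell$ of the smallest box. We claim that
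\begin{equation}\label{eq:omega}
|\omega|\le C|F^q|.
\end{equation}
Indeed, let $\bar\omega$ be the mean of $\omega$, and write $\fq\mathsf n+\xi=\bar\omega+F^q+\p\theta_1$. On a shell of thickness $|X|\ell$ around the box we have $\p\theta_1=-\bar\omega-F^q$. We subtract from $\theta_1$ its mean on the shell, cut it off there, and take $\theta$ to be minus the result. Poincar\'e's inequality on the shell gives $|\omega|\le C|\bar\omega+F^q|$. The constant form $\bar\omega$ has norm at most $(|\Box|/|\T|)^{1/2}|\omega|$ and is absorbed, which proves \eqref{eq:omega}.

In the new integral we now substitute $F+S\omega$ for $F$. This does not affect the other clusters. It turns the new defect into one with $q^0=0$, $\xi=0$ and function $\Phi_\alpha(SF)$, where
\[
\Phi_\alpha(H)=e^{-\cE(q)-G[S\omega]/2+i\bj\cdot\sum_z\omega_z-\la G\omega,H\ra}\;\E\,K_\alpha\big(H+S^2\omega+\pi(q)+S_\perp\zeta\big).
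\]
The form $H=SF$ is closed on $\Box$. Let $|H|_\Box$ be its $\ell^2$ norm there. We claim that
\begin{equation}\label{eq:Phi}
|\Phi_\alpha(H)|\le\sw\,e^{C\Tr M}e^{C|H|_\Box^2}.
\end{equation}

For real $H$ we estimate the Gaussian integral by its maximum, as in \eqref{eq:regulator}. Since $G[S\omega]+2\cE(q)\ge G[F^q]$, the exponent is at most
\[
C|H|_\Box^2+C|\omega||H|_\Box-c\,G[F^q]-c\,G[\zeta].
\]
Then \eqref{eq:omega} gives \eqref{eq:Phi}.

If $H=\p\theta$ on $\Box$, with $\theta$ of mean zero there, put $\wt H=\p(\chi\theta)$. Here $\chi$ is a cutoff in $\Box$ equal to one on $X$. Since $l\ge|X|\ell$, Poincar\'e's inequality gives $|S_\perp^{-1}\wt H|\le C|H|_\Box$. Translating $\zeta$ by $S_\perp^{-1}\wt H$ removes $H$ from the argument of $K_\alpha$, at the price of the factor
\[
\exp\big(\la S_\perp^{-1}\wt H,G\zeta\ra-G[S_\perp^{-1}\wt H]/2\big).
\]
Hence $\Phi_\alpha$ extends to an entire function on the complex exact forms of $\Box$, and \eqref{eq:Phi} holds there by the same estimate.

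\subsubsection*{Step 4. Taylor expansion}
Let $B'^+$ be the block $B'$ enlarged by $\ell'/2$ in all directions, and put
\[
\|F\|_{B'}^2=\sum_{i\le D+1}\ell'^{\,2i}\,|\nabla^iSF|^2_{B'^+}.
\]
By the decay of the symbol of $S$, this quadratic form has norm and trace $\lesssim1$. We choose $\eps=R^{-C}$ so that $M_{B'}=\eps\|\cdot\|_{B'}^2$ satisfies $M_{B'}\le\kappa G$ and $\Tr M_{B'}\le1$.

Let $z_B$ be the corner of the marked block, and regard $H_{z_B}$ as a constant form. Sobolev's inequality gives, for $H=SF$,
\begin{equation}\label{eq:Sobolev}
|H|_\Box\lesssim(|X|/\nu)^{D'/2}\|F\|_{B'},\qquad
|H-H_{z_B}|_\Box\lesssim(|X|/\nu)^{D'/2+1}\|F\|_{B'}.
\end{equation}
In particular $C|H|_\Box^2\le M_{B'}[F]/8$. So the isolated small defects have strong norm $\lesssim\nu^Dg$.

Let $\Pi$ be the orthogonal projection on the exact forms of $\Box$, and let $\Phi_\alpha^{(i)}$ be the Taylor terms of $\Phi_\alpha\circ\Pi$. Below, $\sum_{B'}'$ denotes the sum over the $\nu^{D'}$ marks $B\subset B'$ and over the small defects containing $B$, with the factor $1/|X|$. Powers of $|X|$ are absorbed by the weight $e^{\Lambda|X|}$.

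If $H$ is exact on $\Box$, Cauchy's estimate bounds $\Phi_\alpha-\sum_{i\le2}\Phi^{(i)}_\alpha$ by $C|H|_\Box^3$ times the right side of \eqref{eq:Phi}, with a larger $C$. By \eqref{eq:Sobolev}, the sum $\sum'_{B'}$ of these remainders is
\[
\lesssim\nu^{D'}\nu^{-3D'/2}\,g\,e^{M_{B'}[F]/2}\le\nu^{-1}g\,e^{M_{B'}[F]/2}.
\]
If $H$ is not exact, we are in case (b) and the circulation of $F$ around the time circle is a nonzero element of $\fq\Z$. Then $\|F\|_{B'}^2\ge\ell'^{\,d}/\beta\ge\beta$. The factor $e^{-\eps\beta/8}$ gained from $M_{B'}$ gives the same bound.

By \eqref{eq:Sobolev} again, replacing $\Phi_\alpha^{(2)}(H)$ by $\Phi_\alpha^{(2)}(H_{z_B})$ causes a total error $\lesssim\nu^{-1}g\,\|F\|_{B'}^2$. After this replacement the quadratic terms add up to
\begin{equation}\label{eq:marginal}
|B|\sum_{B\subset B'}\delta'\big[(SF)_{z_B}\big],
\end{equation}
with $|\delta'|\lesssim g$. These are the new marginal defects. In case (a) an old marginal defect has $\Phi^{(2)}_\alpha=K_\alpha$ on closed forms, which gives the last assertion of the proposition.

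It remains to remove the constant and linear terms. The sum of all $\Phi_\alpha^{(1)}(H)$ is $\la\mathsf l,H\ra$. The form $\mathsf l$ is invariant under the old block translations, and its $\ell^2$ norm on a block is $\lesssim g$. Let $\bar{\mathsf l}$ be its mean, and put
\[
V_{B'}(F)={\sum_{B'}}'\big(\Phi_\alpha^{(0)}+\Phi_\alpha^{(1)}(SF)\big)-\la1_{B'}S(\mathsf l-\bar{\mathsf l}),F\ra .
\]
The nonzero frequencies of $\mathsf l$ are at least $2\pi/\ell$. Hence the last functional has norm $\lesssim\nu^{-2D-4}\nu^{D/2}g$. Moreover,
\[
\sum_{B'}V_{B'}=|\T|\Delta e+i\Delta\bj\cdot\sum_zF_z,\qquad i\Delta\bj=\bar{\mathsf l}.
\]
Invariance under conjugation shows that $\Delta e$, $\Delta\bj$ and $\delta'$ are real.

We extract the factor $\exp\sum V_{B'}$ and apply Lemma~\ref{lem:mult} to $-V_{B'}$, with $\epsilon\lesssim\nu^Dg$. The new defects $-V_{B'}$ cancel the constant and linear terms, up to the small functional above. The further defects have norm $\lesssim(\nu^Dg)^{3/2}\le g/\nu$. This ends the proof.
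\end{proof}

\subsection{Iteration}

We fix $\nu_0=R^{C}$, with $C$ a large integer, and put
\[
\ell_j=R\nu_0^j,\qquad g_j=\nu_0^{-9D-j/2}.
\]

\begin{proposition}[Tuning of the metric]\label{prop:tuning}
Consider a gas with blocks of side $R$, metric $G_R$ and strong norm at most $g_0/2$. There is a real symmetric matrix $\delta_0$, with $|\delta_0|\lesssim g_0$ and independent of the torus, with the following property. If the gas is rewritten with the metric $G=G_R+2\delta_0$, then after $j$ steps of type {\rm(a)} with ratio $\nu_0$ its norm is $\lesssim g_j$.
\end{proposition}

\begin{proof}
We change the metric by applying Lemma~\ref{lem:mult} with $V_B=\sum_{z\in B}\delta_0[F_z]$. This creates marginal defects with coefficient $\delta_0$, and the other defects have norm at most $g_0$.

Let $(\delta_j)_{j\ge0}$ be any sequence with $|\delta_j|\le R^{C_2}g_j$. We define a modified flow by replacing, after the $j$th step, the coefficient in \eqref{eq:marginal} by $\delta_j$. By Proposition~\ref{prop:step} and induction, the non-marginal defects have norm at most $g_j$, if $\nu_0$ is large compared with $R^{C_2}$. The increments of $\kappa$ have a small sum.

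The next step would produce the coefficient $\delta_j+\mathsf b_j$, where $|\mathsf b_j|\le R^{C}g_j$ with $C$ independent of $C_2$. The matrix $\mathsf b_j$ involves only small defects, so it does not depend on the torus. It is a uniformly convergent series of finite-dimensional Gaussian integrals, whose densities depend continuously on $\delta_0,\dots,\delta_j$. Hence it is continuous.

For $C_2$ large, the map $(\delta_j)\mapsto(-\sum_{i\ge j}\mathsf b_i)$ sends a compact convex product set continuously into itself. It has a fixed point by the Schauder--Tychonoff theorem. At this point $\delta_{j+1}=\delta_j+\mathsf b_j$, so the modified flow is the true one.
\end{proof}

\section{Integration of the massive modes}\label{sec:massive}

We return to the integral \eqref{eq:integral}. We replace $\phi$ by $\sqrt\lambda\,\phi$ and $\cR_{z,Y}$ by $\lambda^{-1}\cR_{z,Y}(\sqrt\lambda\,\phi)$, and we rescale the notion of admissibility accordingly. The quadratic estimates of Section~\ref{sec:integral} are unchanged, and the cubic one gains a factor $\sqrt\lambda$. We put $\fq=2\pi/\sqrt\lambda$ and $\bj=-\varrho a^d\lambda^{-1/2}(1,0,\dots,0)$.

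\begin{proposition}[Reduction to a gas of defects]\label{prop:massive}
Let $R$ be large, and then $\lambda$ small. For every $n$ there are a metric $G_R$, a real number $e_1$, and a gas with blocks of side $R$ and strong norm at most $e^{-cR}$, such that the integral in \eqref{eq:integral} equals
\begin{equation}\label{eq:reduction}
e^{|\T|(e_1+O(e^{-c\min(\beta,L_0)}))}\Big(\frac{2\pi|\T|}{\lambda\det'\cD}\Big)^{1/2}\,\mathcal I(h/\sqrt\lambda).
\end{equation}
Here $\det'$ omits the zero mode, the error does not depend on $h$, and $e_1$ is bounded uniformly in $n$. The constant $\kappa<1$ does not depend on $R$. The symbol of $G_R$ at zero momentum has time-time entry $a^d+O(e^{-cR})$.
\end{proposition}

\begin{proof}
\subsubsection*{Step 1. A Gaussian measure of finite range}
Completing the square, we write
\[
Q=\tfrac12\,\mathsf C^{-1}[m-\mathsf BF]+\tfrac12\,G_\infty[F],
\]
where the pairings are complex bilinear. By Lemma~\ref{lem:local}, by \eqref{eq:stability} and by the Combes--Thomas argument, the kernels of $J^{-1/2}(\mathsf C-1)J^{-1/2}$, $J^{-1/2}\mathsf B$ and $G_\infty$ are bounded by $Ce^{-c|z-z'|}$.

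We will use the following fact about a complex symmetric quadratic form with positive real part. If some of the variables are fixed and real, then
\begin{equation}\label{eq:Schur}
\Re(\text{critical value in the other variables})\ge\min(\text{real part}).
\end{equation}
Indeed, at the critical point the bilinear and the sesquilinear forms agree. It follows that $\Re G_\infty\ge c$. By conjugation, $G_\infty$ is real.

For constant fields, with a purely temporal $F$, the unscaled action per unit volume is
\[
r^2\big(1-e^{i(\eta-F_0)}\big)+\eta^2/2+i\varrho\eta,
\]
where $\eta$ includes the shift. Its critical value is $F_0^2/2+i\varrho F_0$. This gives the time-time entry $a^d$.

We truncate the kernels of $\mathsf C$, $\mathsf B$ and $G_\infty$ at distance $R$, and call $Q_R$ and $G_R$ the resulting forms. Then $Q-Q_R=\sum_{z,z'}q_{zz'}$, with
\[
|q_{zz'}|\le\tau_{zz'}\|\phi\|^2_{\{z,z'\}},\qquad\tau_{zz'}=Ce^{-cR-c|z-z'|}.
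\]
Let $\mathsf g_F$ be the normalized complex Gaussian measure proportional to $e^{-Q_R}\d m$. Its expectations factorize over sets at distance larger than $R$. The logarithm of its normalization is a Riemann sum of a periodic analytic function, which gives the exponential factor in \eqref{eq:reduction}.

We integrate the global phase, which gives $2\pi$, and fix $\theta$ at one site. The Gaussian integral over the other phases is $(2\pi\lambda)^{(|\T|-1)/2}(|\T|/\det'\cD)^{1/2}$. This gives the second factor in \eqref{eq:reduction}, after a constant per cell is absorbed in $e_1$.

\subsubsection*{Step 2. Expansion}
Let $\mathcal J_z$ be the product of $r_z/\sqrt\varrho$ and the Jacobian of the contour deformation. Let $1_B$ be the indicator that $\phi$ is admissible in $B^*$, and $1_B^0$ the indicator that $\p F=0$ on the plaquettes based in $B$. The remaining integrand is
\[
\prod_B(1^0_B+f_B)\prod_{z,\,|Y|>R}(1+f_{z,Y})\prod_{z,z'}(1+f_{zz'}),
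\]
where
\[
f_B=1_Be^{-\cR_B}\prod_{z\in B}\mathcal J_z-1_B^0,\qquad f_{z,Y}=e^{-\cR_{z,Y}}-1,\qquad f_{zz'}=e^{-q_{zz'}}-1.
\]
The sets $Y$ and the pairs $(z,z')$ are those of $\Z^D$, projected on the torus.

If $\|\phi\|_{B^*}\le\lambda^{-1/8}$, then $f_B$ tends to zero uniformly as $\lambda\to0$. Otherwise we can gain a factor $e^{-\lambda^{-1/4}/2R}$ from $e^{\|\phi\|^2_{B^*}/R}$. Hence
\[
|f_B|\le\eps_\lambda\,e^{\|\phi\|^2_{B^*}/R}\big(1+1_Be^{-\Re\cR_B}\big),
\]
where $\eps_\lambda\to0$ as $\lambda\to0$, for fixed $R$. We split $f_B$ proportionally into two parts, bounded by the two terms. For the other factors we have
\begin{gather*}
|f_{z,Y}|\le C\tau_Y^{1/2}\exp\big(\tau_Y^{1/2}(\|\phi\|_Y^2+N_Y[m^\perp])\big),\\
f_{zz'}=\frac1{2\pi i}\oint_{|s|=\tau_{zz'}^{-3/4}}\frac{e^{-sq_{zz'}}}{s(s-1)}\,\d s .
\end{gather*}

The supports of the three kinds of factors are $B^*$, $Y$, and a shortest path from $z$ to $z'$. We expand the product and group the factors into clusters, according to the blocks within distance $3R$ of their supports. The vorticity $\p F$ vanishes outside the selected blocks, and it takes at most $C^{R^D}$ values on each of them.

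A cluster, together with a value $q^0$ of the vorticity on its selected blocks, is a defect with $\xi=0$. Its function is $K(F)=\int\prod f\,\d\mathsf g_F$. We have thus obtained \eqref{eq:reduction}, and it remains to bound $K$.

\subsubsection*{Step 3. Bound on a defect}
Let $\cY$ be the union of the supports of the first two kinds of factors in the cluster, and let $n_2$ be the number of factors $f_{zz'}$. We put $\sigma=|\cY|+n_2$. The contour integrals contribute $\prod C\tau_{zz'}^{3/4}$, and they replace $Q_R$ by $Q_R+\sum s\,q_{zz'}$.

We integrate exactly the variables $m_z$ with $z\notin\cY$. All Hessians in $m$ have coercive real part, and differ from the identity by an operator of the form $J^{1/2}(\text{bounded})J^{1/2}$. The resulting ratio of determinants is therefore at most $C^\sigma$.

Let $\cQ(m_\cY,F)$ be the critical value of $Q_R$ in the integrated variables, and let $\phi^c$ be the critical point. By the resolvent identity, the terms $s\,q_{zz'}$ change the critical value by at most
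\[
\mathcal M=C\sum\tau_{zz'}^{1/4}\|\phi^c\|^2_{\{z,z'\}},
\]
where the sum is over the pairs in the cluster. Up to $C^\sigma$ and the small constants of Step 2, $|K(F)|$ is thus bounded by
\begin{equation}\label{eq:Kbound}
e^{G_R[F]/2}\int e^{-\Re\cQ+\mathcal M+\cP}\,\d m_\cY .
\end{equation}
Here $\cP$ is the sum of the exponents in the bounds on $f_B$ and $f_{z,Y}$, and the integrand is set to zero where one of the selected indicators $1_B$ vanishes.

By Proposition~\ref{prop:stability}, we have $\cP\le\sum_{B\in\mathcal X}\cP_B+CR^{-1}\|\phi\|^2_{+,\cY}$ for a set $\mathcal X$ of blocks. So the exponent in the integral is at most $-\cW$, where
\[
\cW=\Re\cQ-\mathcal M-\sum_{B\in\mathcal X}\cP_B-CR^{-1}\|\phi\|^2_{+,\cY}.
\]
By \eqref{eq:stability} and \eqref{eq:Schur}, this real quadratic form satisfies $\cW\ge c(|m_\cY|^2+|F|^2)$. The decay of the kernels in Step 1 also gives
\begin{equation}\label{eq:Wtrace}
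\big|\cW-|\eta_\cY|^2/2-G_R[F]/2\big|\le C\|\phi\|^2_{+,\cY}+N[F],\qquad\Tr N\le C\sigma,
\end{equation}
for some $N\ge0$.

We integrate first over $m^\perp$. The exponent in \eqref{eq:Kbound} is exactly quadratic in this variable. Its Hessian is coercive, by comparison with $\cW$, and differs from the identity by at most $C\sigma$ in trace norm, by Lemma~\ref{lem:local}. The integral is therefore at most $C^\sigma\exp(-\min_{m^\perp}\cW)$.

The form $\min_{m^\perp}\cW$ is coercive, and it satisfies \eqref{eq:Wtrace} without the term $|m^\perp|^2$, with larger constants. As $J$ has finite trace, the integral over $(m^0,\eta)$ gives another factor $C^\sigma$. We conclude that \eqref{eq:Kbound} is at most $C^\sigma e^{M_0[F]/2}$, where
\[
M_0=G_R-2\min_m\cW\le(1-c)G_R,\qquad M_0\le CN.
\]
The positive part $M_1$ of $M_0$ with respect to $G_R$ satisfies $M_1\le(1-c)G_R$ and $\Tr M_1\le C\sigma$.

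Finally, $K$ depends only on the values of $F$ within distance $R$ of the supports. Let $\chi$ be a cutoff which equals one there, varies on the scale $R$, and is supported in $X$. We may replace $F$ by $\chi F$ and take $M=\chi M_1\chi$. By the IMS formula, $M\le\kappa G_R$ with $\kappa<1$ independent of $R$.

\subsubsection*{Step 4. Conclusion}
In the strong norm, including the extra factor in the tree bound, the three kinds of factors have weights at most
\[
\eps_\lambda e^{CR^D},\qquad \tau_Y^{1/2}e^{C|Y|}\quad(|Y|>R),\qquad \tau_{zz'}^{3/4}e^{C(1+|z-z'|/R)}.
\]
There are at most $C^j$ connected sets of size $j$ containing a given cell. So the sum of these weights over the factors near a block is at most $e^{-cR}$, if $R$ is large and then $\lambda$ is small. The tree bound finishes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We fix $R$ so large that $e^{-cR}\le g_0/2$, and then $\lambda$ so small that Proposition~\ref{prop:massive} applies. Constants may now depend on $R$ and $\lambda$.

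\subsection{The partition function}

\begin{proposition}[Asymptotics of the partition function]\label{prop:Z}
For every $\varrho$ and $a$ there are a metric $G$, a vector $\bj$ and a real number $e_*$ with the following properties. Let $G_0$ be the symbol of $G$ at zero momentum, and put
\[
\mathcal C=e^{|\T|e_*}\Big(\frac{2\pi|\T|}{\lambda\det'\cD}\Big)^{1/2}.
\]
Then $(G_0)_{00}=a^d+O(1/R)$ and $|\bj_0+\varrho a^d/\sqrt\lambda|\le1$. The limits below are uniform in $\varrho$ and $a$.

\smallskip
\noindent$(i)$ Let $L_0\to\infty$ with $\beta/L_0$ in a compact subset of $(0,\infty)$. Assume that $L_0$, $\beta$ and $y$ are multiples of some $\ell_j\in[L_0^{1-1/(4D)},L_0^{1-1/(8D)}]$. Then, for $|\varphi|\le\pi$ and $|k_i|\le\pi/L$,
\[
Z(h)=\mathcal C\Big(e^{-|\T|G_0[h]/(2\lambda)+i|\T|\,\bj\cdot h/\sqrt\lambda}+\epsilon(h)\Big),
\]
where $\sup|\epsilon|=o(1)$ and $\int|\epsilon|\,\d\varphi=o((\beta/L^d)^{1/2})$.

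\smallskip
\noindent$(ii)$ There is an increasing sequence of integers $\beta\to\infty$, whose consecutive ratios tend to one, and for each of them an integer $L_0\ge\beta^{4D}$, such that for $y=0$,
\[
\log Z(0)=\log\mathcal C+o(|\T|\beta^{-D}).
\]
\end{proposition}

\begin{proof}
We first keep $n$ fixed and apply Propositions~\ref{prop:massive} and~\ref{prop:tuning}. We define $e_*$ and $\bj$ by adding to their initial values all the increments $\Delta e$ and $\Delta\bj$ of the infinite iteration. The tails of these series after $j$ steps are $O(g_j\ell_j^{-D})$ and $O(g_j\ell_j^{-D/2})$.

In case $(i)$ we stop after $j$ steps. The number $N_B$ of blocks is $O(L_0^{1/4})$ and $g_j=O(\ell_j^{-1/2})$, so $N_Bg_j\to0$. The tails of the two series are therefore negligible.

By \eqref{eq:IMS}, a family contributes to \eqref{eq:I} at most
\[
\prod_\alpha\sw_\alpha e^{C\Tr M_\alpha}\ \sum e^{-c|\T||\bar F|^2}.
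\]
The last sum is over the possible means $\bar F$, which form a translate of the lattice dual to the periods, multiplied by $\fq$. This sum is bounded because $D\ge3$, and its integral over $\varphi$ is $O((\beta/L^d)^{1/2})$. The sum of the products over all nonempty families is $O(N_Bg_j)$. The empty family gives the stated term, up to exponentially small contributions from the nonzero points of the dual lattice. This proves $(i)$.

For $(ii)$ we take the integers $\beta=\nu\ell_j$ for which $\nu$ lies between $\beta^{1/(30D)}$ and $2\nu_0\beta^{1/(30D)}$. After $j$ steps the norm is $O(\beta^{-1/3})$, which is much smaller than $\nu^{-8D}$. We make one step of type (a) with ratio $\nu$, so that $\ell'=\beta$. We then make steps of type (b) with the same ratio, until the side $\ell$ of the blocks exceeds $\beta^{4D}$. We take $L_0=100\ell$.

The number of these additional steps is bounded, and each multiplies the norm by at most a constant. So no further tuning is needed. Their increments $\Delta e$, and the tail of the series defining $e_*$, are $O(\beta^{-1/3}\nu^D\beta^{-D})=o(\beta^{-D})$. At the end the number of blocks is bounded, and the estimate above gives $\mathcal I(0)=1+o(1)$.

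All bounds are uniform in $n$. We let $n\to\infty$ along a subsequence on which $G$, $\bj$ and $e_*$ converge.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:sound} and~\ref{thm:spectrum}}

We write $V=L^d$ and use Proposition~\ref{prop:Z}$(i)$.

\subsubsection*{Step 1. Fixing the number of particles}
The main term of $Z(h)/\mathcal C$ has the form
\begin{equation}\label{eq:main}
\exp\Big(-\frac{\chi V}{2\beta}\varphi^2-i\rho_*V\varphi-V\varphi\,u\cdot k-\frac{\beta V}2\Sigma[k]+i\beta V\,u'\cdot k\Big).
\end{equation}
Here $\chi=(G_0)_{00}/(\lambda a^d)$ and $\lambda\rho_*=\varrho+O(\sqrt\lambda)$. The vectors $u$, $u'$ and the positive matrix $\Sigma$ are real. All these quantities depend on $\varrho$ and $a$.

We multiply by $e^{iN\varphi}/2\pi$ and integrate over $\varphi$, with $y=0$. We take $N-\rho_*V=O((V/L)^{1/2})$ and $k=O((\beta V)^{-1/2})$. The ratio $\Tr e^{-\beta H_N(k)}/\Tr e^{-\beta H_N}$ is positive. By \eqref{eq:main}, its phase is
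\[
\beta\big(Vu'-(N-\rho_*V)u/\chi\big)\cdot k+o(1).
\]
Letting $L\to\infty$ with $\varrho$ and $a$ fixed, we conclude that $u=u'=0$. Consequently,
\begin{equation}\label{eq:twist}
\frac{\Tr e^{-\beta H_N(k)}}{\Tr e^{-\beta H_N}}=e^{-\beta V\Sigma[k]/2}+o(1).
\end{equation}

\subsubsection*{Step 2. The determinant}
For a fixed spatial lattice momentum $ap$, the Fej\'er--Riesz theorem writes the symbol of $\cD$ as $\Gamma_p\prod_i|1-z_ie^{ik_0}|^2$. There are boundedly many $z_i$, and $|z_i|\le e^{-c|p|}$. The product over the allowed frequencies $k_0$ is
\[
\Gamma_p^\beta\prod_i|1-z_i^\beta e^{-iay\cdot p}|^2.
\]
For small $p$ exactly one root is close to the unit circle. Since $u=0$, it equals $\exp(-\omega(p)+O(p^2))$, where $\omega(p)=(\Sigma[p]/\chi)^{1/2}$. For $p=0$, the product over $k_0\ne0$ is $\Gamma_0^\beta\beta^2(1+o(1))/(G_0)_{00}$. Therefore
\begin{equation}\label{eq:det}
\mathcal C=(1+o(1))\Big(\frac{2\pi\chi V}\beta\Big)^{1/2}e^{|\T|e_*}\prod_p\Gamma_p^{-\beta/2}\prod_{p\ne0}\prod_i|1-z_i^\beta e^{-iay\cdot p}|^{-1}.
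\end{equation}
The square root cancels against the Gaussian integral over $\varphi$. We obtain, for $N-\rho_*V=O((V/L)^{1/2})$,
\begin{equation}\label{eq:canonical}
\Tr e^{-\beta(H_N-\mathsf E_N)+iay\cdot P}=\prod_{p\in(2\pi/L)\Z^d\setminus\{0\}}\big(1-e^{-\beta\omega(p)+iay\cdot p}\big)^{-1}+o(1),
\end{equation}
where
\[
\mathsf E_N=\mathsf E_*+\mu N+\frac{(N-\rho_*V)^2}{2\chi V}
\]
and $\mathsf E_*$ depends only on $\varrho$, $a$ and $L$.

Take $y=0$ and pass to a subsequence on which $\chi$, $\rho_*$ and $\Sigma$ converge. The allowed values of $\beta/L$ become dense in $(0,\infty)$. By the continuity theorem for Laplace transforms, the counting measure of the eigenvalues of $L(H_N-\mathsf E_N)$ converges to that of $\sum_p\omega(p)a_p^*a_p$. The convergence is weak after multiplication by $e^{-\tau x}$, for any $\tau>0$. In particular
\begin{equation}\label{eq:EN}
E(N)=\mathsf E_N+o(1/L),
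\end{equation}
and the Gibbs weight of the ground state is bounded below.

\subsubsection*{Step 3. Galilean invariance}
We have $H_N(k)=H_N+2k\cdot P+Nk^2$. By \eqref{eq:twist}, the Laplace transform of $2(\beta/V)^{1/2}P$ in the Gibbs state converges to $\exp(\rho_*k^2-\Sigma[k]/2)$. So this random variable converges to a centered Gaussian.

The ground state is positive and has $P=0$, so the limit has an atom at zero. It must therefore be degenerate. This gives
\[
\Sigma=2\rho_*,\qquad\omega(p)=(2\rho_*/\chi)^{1/2}|p|.
\]

\subsubsection*{Step 4. The compressibility}
By \eqref{eq:main}, $\chi$ is the uniform limit of $-2\log|Z(h)/Z(0)|$, taken at $k=0$ and $\varphi=(\beta/V)^{1/2}$, along a fixed sequence of lattice tori. Hence $\chi$ is continuous in $(\varrho,a)$.

Given any large $L$, we choose $\ell_j$ of order $L^{1-1/(6D)}$ and put $L_0=\ell_j\lfloor L/\ell_j\rfloor$. Then $a\to1$. By \eqref{eq:main} again, the variable $(\cN-\rho_*V)(L/V)^{1/2}$ is asymptotically a centered Gaussian in the Gibbs state of $\bK$, for $\beta$ of order $L$.

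Let $N$ be given, with $\lambda N/V$ near $I$. The probability that $\cN\le N$ is continuous in $\varrho$, and it goes from nearly one to nearly zero as $\varrho$ increases. We choose $\varrho$ so that it equals $1/2$. Then $N-\rho_*V=o((V/L)^{1/2})$, and Steps 1--3 apply.

Let $\varsigma=\lfloor(V/L)^{1/2}\rfloor$ and $\mu_L(N)=(E(N+\varsigma)-E(N))/\varsigma$. We regard $\chi$ at $a=1$ as a function of $\mu$. Then \eqref{eq:EN} gives, uniformly in $N$,
\[
\mu_L(N)=\mu+o(1),\qquad \mu_L(N)-\mu_L(N-\varsigma)=\frac\varsigma V\Big(\frac1{\chi(\mu_L(N))}+o(1)\Big).
\]
Along any arithmetic progression with difference $\varsigma$, these slopes are thus an Euler scheme for a differential equation with continuous right side. Since $E(N)/V\to e(\rho)$, we conclude that $e$ is twice continuously differentiable, with
\[
e''=1/\chi(e'),\qquad \mu_L(N)\to e'(\rho).
\]
The same argument applies when $\varrho$ is fixed, $a=1$ and $N=\lfloor\rho_*V\rfloor$. It gives
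\begin{equation}\label{eq:identify}
\mu=e'(\rho_*),\qquad\omega(p)=\cs(\rho_*)|p|.
\end{equation}
Finally, $e''=\lambda(1+O(1/R))$, and $R$ may be taken arbitrarily large as $\lambda\to0$. This proves Theorem~\ref{thm:sound}. Together with Step 2, it proves parts $(i)$ and $(iii)$ of Theorem~\ref{thm:spectrum}.

\subsubsection*{Step 5. Momenta}
Put $n_1=L_0/\ell_j$. Fourier inversion of \eqref{eq:canonical} in $y$ gives part $(ii)$, except that $LP/2\pi$ is determined only modulo $n_1$. In particular, given an energy window of size $O(1/L)$, the momentum $LP/2\pi$ of each eigenvector in it is congruent modulo $n_1$ to an element of a fixed finite set.

We are free to take any $n_1$ between $L/\ell_j-(L/\ell_j)^{1/2}$ and $L/\ell_j$, since then still $a\to1$. The number of choices is at least a positive power of $L$. For a given eigenvector, the same element $p$ of the finite set occurs for a positive proportion of them.

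Now $|P|\le CN$, because the kinetic energy is $O(N)$. A nonzero integer of polynomial size in $L$ has only $L^{o(1)}$ divisors. Hence $LP/2\pi=p$, and part $(ii)$ follows.\qed

\subsection{Proof of Theorem~\ref{thm:Landau}}

\subsubsection*{Step 1. The pressure}
Let $\mathsf p(T,\mu)$ be the pressure in the thermodynamic limit, and $\mathsf p_L$ its value on the torus. We take $a=1$ and apply Proposition~\ref{prop:Z}$(ii)$. Formula \eqref{eq:det} remains valid.

The function $\log\Gamma_p$ is the average over $k_0$ of the logarithm of the symbol of $\cD$, so it is H\"older continuous with exponent $1/2$. As $L\ge\beta^{4D}$, its Riemann sum differs from its integral by $o(\beta^{-D})$. By \eqref{eq:identify} and dominated convergence,
\[
-\frac1{\beta V}\sum_{p\ne0}\sum_i\log|1-z_i^\beta|=\frac{\gamma_d+o(1)}{\cs(\rho_*)^d\,\beta^{D}}.
\]
By Lemma~\ref{lem:rate} below, we also have $\mathsf p_L-\mathsf p=o(\beta^{-D})$. We conclude that
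\begin{equation}\label{eq:pressure}
\mathsf p(T,\mu)=\mathsf p_*(\mu)+\frac{\gamma_d+o(1)}{\cs(\rho_*)^d}\,T^{d+1},\qquad e'(\rho_*)=\mu,
\end{equation}
uniformly for $\mu$ near $e'(\rho)$, where $\mathsf p_*$ does not depend on $T$. This holds first along the sequence $T=1/\beta$. It then holds for all $T\to0$, because $\mathsf p$ is increasing in $T$ and the consecutive ratios of the sequence tend to one.

\subsubsection*{Step 2. The free energy}
The inequality $\Tr e^{-\beta H_N}\le e^{-(\beta-1)E(N)}\Tr e^{-H_N}$ gives
\[
(1-T)\,e+Tf(1,\cdot)\le f(T,\cdot)\le e\qquad\text{for }T\le1.
\]
By the equivalence of ensembles \cite{Rue}, $\mathsf p_*$ is therefore the Legendre transform of $e$, and
\[
f(T,\rho)=\sup_\mu\big(\mu\rho-\mathsf p(T,\mu)\big).
\]
By Theorem~\ref{thm:sound}, the function $\mathsf p_*$ is strictly convex near $e'(\rho)$. So the maximizing $\mu$ tends to $e'(\rho)$ as $T\to0$.

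Choosing $\mu=e'(\rho)$ in the supremum and using \eqref{eq:pressure} gives the lower bound on $f$. Evaluating at the maximizer and using $\mu\rho-\mathsf p_*(\mu)\le e(\rho)$ gives the upper bound, because $\cs$ is continuous. The statement on the entropy follows from the concavity of $f$ in $T$.\qed

\appendix
\section{Rate of the thermodynamic limit}

The following estimate uses the localization method of Robinson \cite{Rob}.

\begin{lemma}\label{lem:rate}
For $T\le1$ and $\mu$ in a bounded set, we have $|\mathsf p_L(T,\mu)-\mathsf p(T,\mu)|\le CL^{-2/3}$, where $C$ may depend on $\lambda$.
\end{lemma}

\begin{proof}
The interaction is at least $\lambda N^2/(2L^d)-CN$. So $\mathsf p_L$ is bounded, and by convexity it is Lipschitz continuous in $\mu$, uniformly in $L$ and $T\le1$.

Let $\Xi^{\rm per}_L$ and $\Xi^{\rm Dir}_L$ be the grand canonical partition functions with periodic and Dirichlet conditions. If $b$ exceeds the range of $w$, placing $j^d$ Dirichlet boxes in a torus gives
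\[
\Xi^{\rm Dir}_L(\mu)^{j^d}\le\Xi^{\rm per}_{j(L+b)}(\mu).
\]

Conversely, take a partition of unity $\sum\chi_i^2=1$, periodic with period $L$, subordinate to cubes of side $L+2b$, and with $|\nabla\chi_i|\le C/b$. The map $\psi\mapsto(\chi_i\psi)_i$ is an isometry from the torus of side $jL$ into the direct sum over $j^d$ Dirichlet boxes. Its second quantization increases the kinetic energy by at most $C\cN/b^2$. It does not increase the interaction, because $w\ge0$. The min-max principle gives
\[
\Xi^{\rm per}_{jL}(\mu)\le\Xi^{\rm Dir}_{L+2b}(\mu+C/b^2)^{j^d}.
\]

We combine the two inequalities, once with $j=1$ in the first and $j\to\infty$ in the second, and once the other way round. This yields $|\mathsf p_L-\mathsf p|\le C(b/L+b^{-2})$, and we take $b=L^{1/3}$.
\end{proof}

\end{document}
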